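\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title{Arithmetic images of quantum representations of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

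\begin{abstract}
We prove that, for every prime $p\geq 7$, the $SO(3)$ quantum representation of a surface of large genus with two marked points of color $p-3$ has arithmetic image. This image is a cocompact lattice of higher rank. The same holds when further points of arbitrary colors are present, and in every genus when there are enough points of color $p-3$. For two marked points we deduce that the $p$-th powers of Dehn twists generate a subgroup of infinite index in the kernel. As there are no unipotents, the proof uses instead exponentially many braids whose supports in the space of conformal blocks are pairwise orthogonal.
\end{abstract}

\section{Introduction and statements}

At prime level the image of a quantum representation lies in a cocompact arithmetic lattice. The purpose of this paper is to decide, for an infinite family of colored surfaces at each prime level $p\geq7$, whether it has finite index. Funar and Pitsch \cite{FP} considered this problem for closed surfaces and tied it to a second one, that of knowing whether the kernel is generated by $p$-th powers of Dehn twists (see also \cite{F3,DS}).

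The images are known to be dense and to have large congruence quotients \cite{FLW,F2,DGS}, but these properties do not distinguish lattices from thin groups. Some small surfaces give triangle groups \cite{FK} or, at level $5$, complex hyperbolic lattices \cite{DM}. In higher rank the closest results concern the Burau and Gassner representations at roots of unity, for which McMullen \cite{McM} asked the same question. Venkataramana \cite{Ven} and Menet and Nguyen \cite{MN} proved arithmeticity in ranges where the Hermitian form is isotropic, by producing unipotent elements. That method cannot apply to quantum representations, which are unitary at one place.

One ingredient of our proof is a relation among powers of Dehn twists on a four-holed sphere. It yields mapping classes which act trivially unless given curves carry a given color. Conjugates of these with orthogonal supports can be multiplied so that their matrix coefficients add, and in this way we prescribe exactly one block of the matrix of a braid. The braid relation then converts this block into a prescribed isometry of a subspace. These steps are modelled on three devices from the theory of computation: Barrington's use of commutators \cite{Bar}, linear combinations of unitaries \cite{CW} and oblivious amplitude amplification \cite{BCCKS}. A strong approximation argument in the manner of Kneser \cite{Kn} takes us from the subspace to the whole space.

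\subsection{Quantum representations}

Let $p\geq 7$ be a prime and $\zeta$ a primitive $p$-th root of unity. Set $K=\Q(\zeta)$, $\OO=\Z[\zeta]$ and $F=\Q(\zeta+\zeta^{-1})$. Let $\Sigma$ be a closed connected oriented surface with banded points colored by elements of $\{0,2,\ldots,p-3\}$. The $SO(3)$-TQFT of \cite{BHMV} associates to $\Sigma$ a Hermitian $K$-vector space $V(\Sigma)$, the space of conformal blocks, and a projective representation $\rho_p$ of the pure mapping class group.

We denote by $\Gamma(\Sigma)\subset U(V(\Sigma))$ the group generated by the Dehn twists, normalized to have order dividing $p$. It preserves an $\OO$-lattice \cite{GM}; see \cite[\S 13]{GM} for the choice of scalars when $p\equiv1 \pmod 4$. The form is definite at one real place $\infty_0$ of $F$. The stabilizer of the lattice in $SU(V(\Sigma))$ is thus a cocompact lattice in the product of the real special unitary groups.

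\begin{definition}
The image of $\rho_p$ is \emph{arithmetic} if $\Gamma(\Sigma)$ contains a finite index subgroup of this stabilizer.
\end{definition}

\subsection{Main results}

\begin{theorem}\label{main}
For every prime $p\geq 7$ there is an integer $n_p$ with the following property. Let $\Sigma$ have genus $g\geq0$, with $s\geq 2$ points of color $p-3$ and $r\geq0$ further points of arbitrary colors. If
\[ g+s\ \geq\ n_p+\frac{p-7}{2}\,r,\]
then the image of $\rho_p$ is arithmetic.
\end{theorem}

Let $M_g$ be the mapping class group of the closed surface and $M_{g,2}$ the pure mapping class group with two marked points. We write $M_{g,2}[p]$ for the subgroup generated by the $p$-th powers of Dehn twists.

\begin{corollary}\label{kernel}
Let $p\geq7$ be prime, color both points by $p-3$, and let $g$ be large enough.
\begin{enumerate}
\item The group $\rho_p(M_{g,2})$ is an irreducible cocompact lattice in a product of $\frac{p-3}{2}$ groups $PU(a,b)$ with $a,b\geq4$. In particular it is finitely presented, it has property (T), and $\dim H^2(\rho_p(M_{g,2}),\R)=\frac{p-3}{2}$.
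\item The surface braid group $\ker(M_{g,2}\to M_g)$ already has arithmetic image.
\item The kernel of $\rho_p$ projects onto a finite index subgroup of $M_g$, and it contains $M_{g,2}[p]$ with infinite index.
\end{enumerate}
\end{corollary}

The color $p-3$ plays the role of the standard representation of $SU(2)$. The case $g=0$, $r\leq1$ therefore reads:

\begin{corollary}
Let $p\geq 7$ be prime. For all large $n$, every irreducible summand of the unitary Jones representation of $B_n$ at a primitive $p$-th root of unity has arithmetic image.
\end{corollary}

Write $\V_n$ for the space of conformal blocks of the sphere with $n$ points of color $p-3$. In section \ref{reduction} we deduce the theorem from the following special case. Its proof occupies sections \ref{supports} and \ref{evaluation}.

\begin{proposition}\label{sphere}
Every residue class modulo $p-4$ contains arbitrarily large $n$ for which the image of $\rho_p$ on $\V_n$ is arithmetic.
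\end{proposition}

\begin{remark}
We do not settle the case of closed surfaces without marked points considered in \cite{FP}, nor that of a single marked point. Two points of color $p-3$ are needed in Lemma \ref{three}. The orthogonality relation (\ref{switch}) requires $p\geq7$. We have not estimated $n_p$.
\end{remark}

\section{Arithmetic subspaces of conformal blocks}\label{reduction}

\subsection{The setting of the TQFT}

It is convenient to replace a color $c$ by its \emph{label} $\min(c+1,p-1-c)\in\{1,\ldots,m\}$, where $m=\frac{p-1}{2}$. The colors $0$ and $p-3$ get the labels $1$ and $2$. A \emph{hole} is a marked point or a boundary component. We use the following facts.

\begin{enumerate}
\item[(A)] Cutting along disjoint curves splits $V(\Sigma)$ orthogonally according to their labels. Each summand is the tensor product of the spaces of the pieces, up to rescaling the form. With $\zeta$ suitably chosen, a Dehn twist acts by $\zeta^{\alpha^2-1}$ where its curve has label $\alpha$. These $m$ numbers are distinct \cite{BHMV}.
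\item[(B)] A pair of pants labeled $(2,\alpha,\beta)$ has a space of dimension one if $|\alpha-\beta|=1$ or $\alpha=\beta=m$, and of dimension zero otherwise. In particular $\dim\V_n\to\infty$.
\item[(C)] The group $\Gamma(\Sigma)$ is absolutely irreducible (\cite[Corollary A.4]{Go}, based on \cite{KS}).
\item[(D)] Consider a disk with $j\geq3$ holes labeled $2$. The sum of its spaces over all outer labels is the Jones representation of $B_j$. We normalize the half twists as
\[\sigma_i=1-(1+t)P_i,\qquad P_iP_{i\pm1}P_i=\lambda P_i,\qquad \lambda=\frac{t}{(1+t)^2}.\]
Here $t=\zeta^{-4}$, and $P_i$ is the orthogonal projector onto the summand where the curve around the holes $i,i+1$ has label $1$. At $\infty_0$ the closure of the image of the pure braid group contains the product of the special unitary groups of all summands \cite[Theorem 0.1]{FLW}. The $P_i$ vanish precisely on the one-dimensional summands.
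\end{enumerate}

Since the form is definite at $\infty_0$, every subspace $X$ is non-degenerate. We write $\pr_X$ for the orthogonal projector onto it, and we let $SU(X)$ act trivially on $X^\perp$. The \emph{rank} of $X$ at a real place is $\min(a,b)$, where $(a,b)$ is the signature.

\begin{lemma}\label{signature}
For large $n$ the space $\V_n$ has rank at least $4$ at every real place other than $\infty_0$.
\end{lemma}
\begin{proof}
Suppose that all $\V_n$ are definite at some place. Then there are arbitrarily long sequences of nonzero Hilbert space projections satisfying the Temperley--Lieb relations, with $\lambda>1/4$. By \cite{Wen}, $\lambda^{-1}=4\cos^2(\pi/l)$ for an integer $l$. This forces $l=p$ and determines the place. At any other place some $\V_j$ is therefore indefinite, and $\V_n$ contains $\V_j\otimes\V_{n-j+2}$.
\end{proof}

\subsection{Enlarging an arithmetic subspace}

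Fix a real place $\infty_1\neq\infty_0$. In this subsection ranks are taken at $\infty_1$. Let $V=V(\Sigma)$ and let $\Gamma\subset U(V)$ preserve a lattice. Call a subspace $X$ \emph{arithmetic} for $\Gamma$ if $\Gamma\cap SU(X)$ is an arithmetic subgroup of $SU(X)$. Subspaces of arithmetic subspaces are arithmetic.

We use three classical results. If $X$ has positive rank, then $SU(X)$ has strong approximation away from $\infty_1$ \cite[Theorem 7.12]{PlR}. If it has rank at least $2$, then a non-central normal subgroup of an arithmetic subgroup has finite index \cite{Mar}. Under the same hypothesis every arithmetic subgroup is a congruence subgroup. Indeed, the congruence kernel is central by work of Rapinchuk and Tomanov \cite[Chapter 9]{PlR}, and the metaplectic kernel is trivial because $SU(a,b)$ is not simply connected \cite{PrR}.

\begin{lemma}\label{hyperplanes}
Let $X_1\neq X_2$ be arithmetic hyperplanes of a subspace $X$. If $X_0=X_1\cap X_2$ has rank at least $2$, then $X$ is arithmetic.
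\end{lemma}
\begin{proof}
Put $G=SU(X)$ and $G_i=SU(X_i)$, viewed as $F$-groups. Let $a_i\in X$ be a nonzero vector orthogonal to $X_i$, for $i=1,2$. Choose a principal congruence subgroup $\mathcal U\subset G(\mathbb A_f)$ such that $\Gamma_i=G_i(F)\cap\mathcal U$ lies in $\Gamma$ for $i=1,2$. Witt's theorem and strong approximation for the stabilizer of a vector give, for $v,w\in X$,
\begin{equation}\label{localglobal}
w\in(\mathcal U\cap G_i(\mathbb A_f))\,v\ \Longrightarrow\ w\in\Gamma_i v .
\end{equation}
Since $\Gamma_2$ is Zariski dense in $G_2$, there is $h_0\in\Gamma_2$ such that $v_0=h_0a_1$ has a nonzero projection $c$ to $X_0$. Let $S$ be a finite set of places containing the real ones and those dividing $2p$. We take it so large that, outside $S$, the group $\mathcal U$ imposes no congruence and the lattice meets all the subspaces determined by $X,a_1,a_2,c$ in unimodular summands. A vector is \emph{primitive} if it is integral and nonzero modulo every prime of $K$ not above $S$. Outside $S$, in a unimodular local lattice of dimension at least $3$, the primitive vectors of any given integral norm form exactly one orbit of the integral special unitary group.

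Let $h\in G(F)\cap\mathcal U$ be close to $h_0$ at the places of $S\setminus\{\infty_1\}$, and set $v=ha_1$. We claim that $h\in\langle\Gamma_1,\Gamma_2\rangle$.

We first make $\pr_{X_1}v$ primitive. This can fail only at the finitely many primes dividing $\langle v,c\rangle\neq0$, and it fails where $v$ is proportional to $a_1$. The group $SU(X_2\cap c^\perp)$ preserves $\langle v,c\rangle$. Over each residue field it is perfect and moves the line of $a_1$, so the stabilizer of that line has index greater than $2$. At most two primes of $K$ lie over a given prime of $F$. Hence, by strong approximation, some element of $\Gamma_2\cap SU(X_2\cap c^\perp)$ which is close to $1$ at $S\setminus\{\infty_1\}$ removes all the proportionalities. We multiply $h$ on the left by it.

Let $z\in Ka_1+Ka_2$ satisfy $\langle z,a_1\rangle=\langle v,a_1\rangle$ and $\langle z,a_2\rangle=\langle a_1,a_2\rangle$. The number $\nu=\langle a_1,a_1\rangle-\langle z,z\rangle$ is integral outside $S$, and it is close to $\langle c,c\rangle\ne0$ at $S\setminus\{\infty_1\}$. By the Hasse principle and strong approximation for $G_0$, there is a primitive $y\in X_0$ of norm $\nu$ which is close to $c$ at the finite places of $S$.

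Put $w=z+y$. This vector has the same norm as $a_1$ and $v$. Moreover $\langle w,a_2\rangle=\langle a_1,a_2\rangle$ and $\langle w,a_1\rangle=\langle v,a_1\rangle$. The hypothesis of (\ref{localglobal}) now holds for $(a_1,w)$ with $i=2$, and for $(v,w)$ with $i=1$. Outside $S$ this follows from primitivity. At the finite places of $S$ it follows from the implicit function theorem, since $v$ and $w$ are close to $v_0$ and the projections of $v_0$ to $X_1,X_2$ have nonzero norm. Hence $ha_1\in\Gamma_1\Gamma_2a_1$. The stabilizer of $a_1$ in $G(F)\cap\mathcal U$ is $\Gamma_1$, which proves the claim.

Thus $\langle\Gamma_1,\Gamma_2\rangle$ is open in $G(F)$ for the topology of the adeles away from $\infty_1$. By strong approximation it is the intersection of $G(F)$ with an open subgroup. The latter contains the real factors, which are connected. So $\langle\Gamma_1,\Gamma_2\rangle$ is a congruence subgroup.
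\end{proof}

\begin{proposition}\label{growth}
Suppose that $\Gamma$ contains $\Gamma(\Sigma)$ up to scalars and has an arithmetic subspace of rank at least $4$. Then $V$ is arithmetic for $\Gamma$.
\end{proposition}
\begin{proof}
Let $X$ be a maximal arithmetic subspace containing the given one. Suppose that some translate $\gamma X$ is neither equal nor orthogonal to $X$. Choose a plane $Y\subset\gamma X$ of rank one, contained neither in $X$ nor in $X^\perp$. The group $\Gamma\cap SU(Y)$ is irreducible on $Y$, so it contains some $h$ with $hX\neq X$. The space $X^0=X\cap hX$ contains $X\cap Y^\perp$ and thus has rank at least $2$.

Take $a\in hX\setminus X$ and a flag $X^0\subset X^1\subset\cdots\subset X$ with steps of dimension one. The space $X^0+Ka\subset hX$ is arithmetic. Lemma \ref{hyperplanes}, applied successively to $X^{i}+Ka$ and $X^{i+1}$, shows that $X+Ka$ is arithmetic. This contradicts maximality.

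Distinct translates of $X$ are therefore orthogonal. A Dehn twist not preserving $X$ would permute $p$ of them cyclically and would have $p$ distinct eigenvalues, contrary to (A). So $X=V$ by (C).
\end{proof}

\subsection{Isolating the label $2$}

The \emph{support} of a unitary operator is $\supp h=\im(h-1)$, the orthogonal complement of its fixed space. We have $\supp hh'\subset\supp h+\supp h'$. If the two supports are orthogonal, then $hh'-1=(h-1)+(h'-1)$. By definiteness at $\infty_0$, we have $\langle (h-1)v,v\rangle=0$ only when $hv=v$.

\begin{lemma}\label{three}
Consider a disk with three holes labeled $2,2,\beta$. There is an element $w$ of $[PB_3,PB_3]$ which acts trivially for all $\beta\neq2$ and all outer labels, and which is not scalar on $\V_4$.
\end{lemma}
\begin{proof}
By (B) the space has dimension at most one, unless the outer label equals $\beta\geq2$, when it has dimension two. Let $T_1,T_2$ be the twists around the holes $1,2$ and $2,3$.

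Fix $3\leq\beta\leq m$. Rescaled to have determinant one, $T_1$ and $T_2$ have eigenvalues $t^{\pm1}$ and $t^{\pm i}$, where $2i\equiv\beta\pmod p$. Choose $j$ with $ij\equiv1\pmod p$, so that $i,j\not\equiv0,\pm1$. For rank one projectors $P,Q$ of a plane we have
\begin{multline}\label{trace}
\tr\bigl(aP+a^{-1}(1-P)\bigr)\bigl(bQ+b^{-1}(1-Q)\bigr)\\
=\frac ab+\frac ba+(a-a^{-1})(b-b^{-1})\tr PQ .
\end{multline}
This is symmetric in $a,b$, so $T_1^iT_2^j$ and $T_1T_2$ have the same trace. By the lantern relation $T_1T_2$ is projectively an inverse Dehn twist, and its eigenvalues are distinct. Hence $w_\beta=(T_1^iT_2^j)^p$ is scalar on the space labeled $\beta$.

On $\V_4$ the trace of $T_1^iT_2^j$ is given by (\ref{trace}) with $a=t^i$, $b=t^j$ and $\tr PQ=\lambda$. In the embedding $t\mapsto-\exp(\pi\sqrt{-1}/p)$ its modulus is at least
\[\frac{\sin^2(2\pi/p)}{\sin^2(\pi/2p)}-2>2.\]
So $w_\beta$ is not scalar on $\V_4$.

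Let $N_\beta$ be the normal closure of $w_\beta$. The group $[\cdots[[PB_3,N_3],N_4],\ldots,N_m]$ acts trivially when $\beta\neq2$. By (D) and the simplicity of $PU(2)$, it is dense in $SU(\V_4)$.
\end{proof}

\begin{lemma}\label{isolate}
Let $\Sigma'\subset\Sigma$ be a connected subsurface containing two marked points $x,y$ labeled $2$, and label its boundary by $2$. Suppose that $\Gamma(\Sigma')$ is Zariski dense in $PGL(V(\Sigma'))$, and that a curve around $x,y$ can take the label $1$ in $V(\Sigma')$. Consider the pure mapping classes of $\Sigma'$ which act trivially whenever some boundary label differs from $2$. They form a normal subgroup, which is again Zariski dense in $PGL(V(\Sigma'))$.

For a disk with holes labeled $2$, two of which are marked points, the same holds simultaneously for all outer labels, the condition being imposed on the holes only.
\end{lemma}
\begin{proof}
For each boundary curve, place $w$ in a disk whose holes are $x$, $y$ and that curve. The hypothesis on $x,y$ ensures that $\V_4$ occurs, so $w$ is not scalar. Its normal closure is Zariski dense, and it acts trivially unless the curve has label $2$. Now take the iterated commutator of these normal subgroups. For the disk, use (D) and the fact that a normal subgroup of a product of non-abelian simple groups which projects nontrivially to each factor is the whole product.
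\end{proof}

\subsection{Proof of Theorem \ref{main}}

Fix two points $x,y$ labeled $2$. Call a surface \emph{good} if its image is arithmetic, its space has rank at least $4$ at all real places but $\infty_0$, and a curve around $x,y$ can take the label $1$.

Suppose that $\Sigma'$ is obtained from $\Sigma$ by replacing one of the following pieces, not containing $x$ or $y$, by a point labeled $2$:
\begin{enumerate}
\item a one-holed torus;
\item a disk containing one point labeled $\alpha\geq3$ and $\alpha-2$ points labeled $2$;
\item a disk containing $p-3$ points labeled $2$.
\end{enumerate}
By (B) each piece has a one-dimensional space when its boundary is labeled $2$. So $V(\Sigma')$ is a subspace of $V(\Sigma)$. If $\Sigma'$ is good, then Lemma \ref{isolate} and the normal subgroup theorem show that this subspace is arithmetic for $\Gamma(\Sigma)$. By Proposition \ref{growth}, $\Sigma$ is good.

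Proposition \ref{sphere}, Lemma \ref{signature} and the third move give an integer $n_p\geq p$ such that the sphere with $n$ points labeled $2$ is good for every $n\geq n_p$. Given $\Sigma$, we discard the points labeled $1$. The first move turns $\Sigma$ into a sphere with $g+s$ points labeled $2$. The second removes each of the other points while lowering this number by $\alpha-3\leq\frac{p-7}{2}$. We end with a good sphere, so $\Sigma$ is good. \qed

\begin{proof}[Proof of Corollary \ref{kernel}]
The surface is good and $F$ has $\frac{p-1}{2}$ real places. This gives the first assertion, where $H^2$ is computed as in \cite{FP} by Matsushima's theorem \cite[Chapter VII]{BW}. The surface braid group is normal, and it contains the twist around the two points, which is not scalar. The second assertion then follows from the normal subgroup theorem.

Consequently the product of this group with $\ker\rho_p$ has finite index in $M_{g,2}$. On the other hand, $M_{g,2}[p]$ projects into the subgroup of $M_g$ generated by $p$-th powers of twists, which has infinite index \cite{F1}.
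\end{proof}

\section{Braids with small support}\label{supports}

From now on all marked points have label $2$ and lie on a circle in the sphere, and $V=\V_n$. An \emph{interval} $I$ is a disk neighborhood of an arc of the circle, identified with the set of marked points it contains. We write $V(I,\alpha)$ for its space with outer label $\alpha$, and $V(I)=V(I,2)$. The projector onto the summand of $V$ where $\partial I$ has label $2$ is $\Pi_I$.

For a family $\FF$ of disjoint intervals, put $\Pi_\FF=\prod_{I\in\FF}\Pi_I$ and write
\[\im\Pi_\FF=V[\FF]\otimes\bigotimes_{I\in\FF}V(I),\]
where $V[\FF]$ is the space of the complement. A braid is \emph{outside} $\FF$ if it comes from a pure mapping class of the complement. It then acts on the first factor only.

A braid is \emph{short} if its word length in $B_n$ is $e^{o(n)}$, uniformly in all choices. In this section operator norms are taken at $\infty_0$. An operator $h$ is \emph{near $1$} if $\|h-1\|\leq\frac14$. This property passes to commutators, since $\|[h,h']-1\|\leq2\|h-1\|\,\|h'-1\|$.

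\subsection{Estimates for word lengths}

\begin{lemma}\label{short}
Suppose that $\FF$ leaves two marked points $x,y$ uncovered and that $\dim V[\FF]\geq2$. For every $v$ with $\Pi_\FF v\neq0$ there is a short braid $h$ outside $\FF$, near $1$, with $\supp h\subset\im\Pi_\FF$ and $hv\neq v$.
\end{lemma}
\begin{proof}
Fix an integer $b$. Divide the holes of the complement, other than $x,y$, into at most $\lceil n/b\rceil$ batches of at most $b$ holes.

Given a batch and two adjacent holes, take a disk containing just these holes and $x,y$, together with the arc joining the adjacent ones. We choose it so that its standard pure braid generators have length $n^{O(1)}$. Consider the elements near $1$ in the subgroup given by Lemma \ref{isolate} for this disk. They generate a group whose closure contains the product of the special unitary groups. Hence finitely many of them generate an algebra containing the projector $P_i$ of the two adjacent holes. These can be taken from a finite list of words depending only on $b$.

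Let $\mathcal B_l$ be the union of these finite sets for the $l$-th batch, over all pairs of adjacent holes. Its elements act trivially unless the whole batch is labeled $2$. Its commutant on $V[\FF]$ consists of scalars, because the $P_i$ act irreducibly.

Choose $h_1\in\mathcal B_1$ not scalar on $V[\FF]$. Inductively put $h_{l+1}=[h_l,h']$, where $h'\in\mathcal B_{l+1}$ does not commute with $h_l$ on $V[\FF]$. This commutator is not scalar, since the spectrum of an operator near $1$ is not invariant under a nontrivial rotation. The last term $h_*$ is near $1$, is supported in $\im\Pi_\FF$, and has length at most $C_b\,n^{O(1)}2^{n/b}$.

The Temperley--Lieb algebra is spanned by monomials of length at most $n^2$, and $P_i$ is a linear combination of $1$ and $\sigma_i^2$. So braids outside $\FF$ of length $n^{O(1)}$ span $\End V[\FF]$. One of them, say $f$, satisfies $(h_*-1)fv\neq0$. Take $h=f^{-1}h_*f$, and let $b$ tend slowly to infinity with $n$.
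\end{proof}

\subsection{Nested intervals}

Put $q=p-3$, and let $*$ denote the label $\min(4,p-4)$. A curve around three holes labeled $2$ has label $2$ or $*$.

Let $D$ be an interval of $q$ points and $\tau$ the interval of its first three points. By (B), a basis of $V(D,\alpha)$ is indexed by the walks of length $q$ on $\{1,\ldots,p-1\}$ from $1$ to whichever of $\alpha,p-\alpha$ is odd. For $\alpha=2$ there is only the increasing walk. Thus
\begin{equation}\label{switch}
\dim V(D)=1,\qquad \Pi_D\Pi_\tau=0 .
\end{equation}
For $\alpha=*$ the walk has one backward step. So $\dim V(D,*)=q-1$, and $\Pi_\tau V(D,*)$ is the tensor product of the plane $V(\tau)$ with a line. We identify it with $V(\tau)$.

A \emph{tree} on an interval $O$ is a sequence $\FF_0=\{O\},\FF_1,\ldots,\FF_l$ of partitions of $O$ into intervals, with $l=O(\log n)$, such that each member of $\FF_j$ either belongs to $\FF_{j+1}$ or is the union of exactly $q$ of its members. The members of $\FF_l$ are the \emph{leaves}, and we assume that their spaces $V(I)$ are nonzero. By (\ref{switch}), the subspace of $V(O)$ where all intervals of the tree have label $2$ is a copy of $\bigotimes_{I\in\FF_l}V(I)$. A partition is the set of leaves of a tree when its cardinality is $1$ modulo $q-1$.

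Suppose now that the circle reads $D,x,y,O$, where $x,y$ are single points. Then
\[\ker\Pi_D\cap\im\Pi_O=V(D,*)\otimes V(O).\]

\begin{proposition}\label{probe}
There is a nonzero $e\in V(D,*)$, depending only on $p$, with the following property. Given a tree on $O$, put $L=e\otimes\bigotimes_{I\in\FF_l}V(I)$. Then there is a short braid $k$ outside $\FF_l$, near $1$, such that:
\begin{enumerate}
\item $\supp k\subset(L+\im\Pi_D)\cap\im\Pi_{\FF_l}$;
\item $\Pi_Dk$ is injective on $L$;
\item $(1-\Pi_D)(k-1)(1-\Pi_D)=c\,\pr_L$ for some $c\in K^\times$.
\end{enumerate}
\end{proposition}
\begin{proof}
We prove the first two assertions by induction on $l$. They imply the third, because $L$ is the tensor product of a line in $V[\FF_l]$ with the spaces of the leaves, and $k$ moves that line.

Let $l=0$, and let $z$ be the point of $D$ adjacent to $O$. The space $V[\{O\}]=\V_p$ has dimension $p-2$. Let $Y$ be the subspace where the curve around $y,O,z$ has label $2$. Both $Y$ and $\im\Pi_D$ are planes in it, by (\ref{switch}). Both contain the line on which the curve around $y,O$ has label $1$. If they were equal, this plane would contain the images of the projectors $P_i$ of the pairs $(x,y)$, $(y,O)$, $(O,z)$, and it would be killed by those inside $D$. This contradicts irreducibility.

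So $Y$ projects onto a line $Ke$ of $\ker\Pi_D$. Apply Lemma \ref{isolate} to the disk with holes $y,O,z$. It gives a braid $k_0$ near $1$, supported in $Y\otimes V(O)$, which does not preserve the common line. Then $k_0$ does not preserve $\ker\Pi_D$, and both assertions hold.

Suppose that $k_j$ and $L_j$ have been constructed, and take a nonzero $v\in L_{j+1}\subset L_j$. The vector $\Pi_Dk_jv$ is nonzero and lies in $\im\Pi_{\FF_{j+1}}$. Lemma \ref{short}, applied to $\FF_{j+1}\cup\{D\}$, gives a braid $h$ moving $k_jv$. Put
\[k_{j+1}=k_j^{-1}hk_jh^{-1}.\]
Since $k_j$ commutes with $\Pi_{\FF_{j+1}}$, the braid $k_{j+1}$ is trivial on the kernel of this projector. On its image, $k_j$ is supported in $L_{j+1}+\im\Pi_D$, a space preserved by $h$. This proves the first assertion.

For the second it suffices to see that $\Pi_Dk_{j+1}v\neq0$. Otherwise $v'=k_{j+1}v-v$ lies in $\ker\Pi_D$. As $hv=v$, we have $k_jv'=(h-1)k_jv$, which is a nonzero vector of $\im\Pi_D$. So $k_jv'$ is orthogonal to $v'$, which is impossible because $k_j$ is near $1$.

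There are $O(\log n)$ steps, and each one doubles the length and adds that of two short braids. Hence $k_l$ is short.
\end{proof}

We call $k$ a \emph{probe} with \emph{root} $D$. Conjugating by a braid inside $D$, we may replace $e$ by any vector of its orbit. This orbit spans $V(D,*)$.

\section{Prescribing matrix coefficients}\label{evaluation}

\subsection{The configuration}

We arrange along the circle, in this order,
\[D_0,\ \text{two points},\ D_1,\ \text{two points},\ D_2,\ D_3,\ \tau_4,\ C,\ \text{free points},\ R.\]
Each $D_i$ has $q$ points, and $\tau_i\subset D_i$ consists of its first three. The interval $\tau_4$ has three points, and $R$ has $q^d$ points with $d\geq3$. The generators $\sigma_1,\sigma_2$ are the half twists inside $\tau_0$.

Choose $|C|$ so that Lemma \ref{signature} applies to $\V_{|C|-1}$ and $|C|+7$ lies in the prescribed class modulo $q-1=p-4$. Then choose a large number of free points such that
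\begin{equation}\label{count}
n\equiv|C|+7\pmod{q-1}.
\end{equation}
From now on only $d$ varies, and \emph{fixed} means independent of $d$.

Let $P^\circ$ be the projector $P_i$ of the first two points of $C$. For a space $X$ on which it acts, we write $X^\circ$ and $X^\bullet$ for its image and kernel. Thus $V(C)^\circ\cong\V_{|C|-1}$. All braids constructed before section \ref{end} commute with $P^\circ$.

The complete $q$-ary tree on $R$, whose leaves are points, determines a line in $V(R)$. It also determines a line in $V(I)$ for each of its intervals $I$ of $q^2$ points. Let $D_I$ and $\tau_I$ be the first $q$ and the first three points of $I$. By (D), some fixed braid inside $I$ carries this line to one killed by neither $\Pi_{D_I}$ nor $\Pi_{\tau_I}$. Let $f_R$ be the product of copies of this braid in all such $I$, and let $\Omega$ span the image under $f_R$ of the line in $V(R)$.

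The space $H=V[\{R\}]$ is fixed. We identify it with $H\otimes\Omega\subset V$, which only rescales the form, and we denote by $J$ the projector onto it. Finally put
\[\mathcal T=\im\Pi_{\tau_0}=V(\tau_0)\otimes V[\{\tau_0\}],\qquad M=\Pi_{D_0}\Pi_{\tau_1}\Pi_{D_2},\]
and $\MM=V[\{D_0,\tau_1,D_2,R\}]$. Then $\im MJ=V(\tau_1)\otimes\MM$.

\subsection{Three auxiliary braids}

We use probes with the following roots and leaves. The points which are not mentioned are also leaves.
\[
\begin{array}{c|c|l}
 & \text{root} & \text{leaves}\\ \hline
u_1,u_2 & D_0 & \tau_1,\ \tau_2,\ D_3,\ C,\ R\\
k & D_1 & D_0,\ \tau_2,\ D_3,\ \tau_4,\ C,\ R\\
k' & D_1 & D_0,\ D_2,\ \tau_3,\ \tau_4,\ C,\ R
\end{array}
\]
In each row the number of leaves is $n-|C|-6\equiv1$ modulo $q-1$, by (\ref{count}), so there is a fixed tree with these leaves. For $k$ and $k'$ we continue this tree by the complete tree on $R$, and we conjugate the resulting probe by $f_R$. The probes $u_1,u_2$ are outside $R$. We choose them for $d=3$, where $\partial R$ takes every label, and we use the same mapping classes for all $d$.

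\medskip\noindent\emph{The braid $u$.} Let $\FF$ be the family of leaves in the first row. In $V[\FF]$ the probe $u_i$ is attached to a line $K\ell_i$, where $\ell_i=e_i\otimes\omega$ with $e_i\in V(D_0,*)$ and $\omega$ independent of $i$. Choose the $e_i$ so that their projections form a basis of $V(\tau_0)$. On $\ker\Pi_{D_0}$ we have $\Pi_{D_0}u_iv=\langle v,\ell_i\rangle z_i$, with $z_i\neq0$.

Since $u_1$ is near $1$, the map $\Pi_{D_0}u_1$ is injective on $\im\Pi_{D_0}$. Choose $f$ in the subgroup given by Lemma \ref{isolate} for the complement of $\FF\cup\{D_0\}$, so that $\Pi_{D_0}u_1fz_2\notin Kz_1$. For $v\in\ker\Pi_{D_0}$ we have
\[\Pi_{D_0}u_1fu_2v=\langle u_2v,\ell_1\rangle z_1+\langle v,\ell_2\rangle\,\Pi_{D_0}u_1fz_2 .\]
This vanishes exactly when $v$ is orthogonal to $\ell_1$ and $\ell_2$. So the restriction of this map to $\Pi_{\tau_0}V[\FF]$ is injective on the plane $V(\tau_0)\otimes\omega$ and zero on its orthogonal complement.

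Choose $f'$ in the same subgroup so that $f'$ carries the image plane to one which projects injectively to the summand where $\partial D_1$ has label $*$. Put $u=f'u_1fu_2$.

\medskip\noindent\emph{The braids $k,k'$.} Let $H'$ be the space of the complement of $D_0,D_1,D_3,C,R$, with label $*$ on $D_1$ and label $2$ on the others. The subspaces attached to $k$ and $k'$ by Proposition \ref{probe} are fixed subspaces of $H$ of the form
\[L=e\otimes E\otimes V(C),\qquad L'=e\otimes E'\otimes V(C),\]
where $E,E'\subset H'$ have dimension $4$. We use the same $e\in V(D_1,*)$ for both, chosen so that $\bar e=\Pi_{\tau_1}e\neq0$. Let $c,c'$ be the corresponding scalars.

The projected plane obtained from $u$, tensored with $V(\tau_2)$, is a third subspace $E''\subset H'$ of dimension $4$. As there are many free points, $\dim\Pi_{D_2}H'\geq4$. By (D) we may conjugate $k$ by a fixed braid outside $\{D_0,D_1,D_3,C,R\}$ so that $\pr_E$ is injective on $E''$ and $\Pi_{D_2}$ is injective on $E$. We then have
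\begin{equation}\label{supps}
\begin{gathered}
\supp u\subset\im\Pi_{\tau_1}\Pi_{\tau_2}\Pi_{D_3},\\
\supp k\subset\im\Pi_{D_0}\Pi_{D_3},\qquad
\supp k'\subset\im\Pi_{D_0}\Pi_{\tau_3}.
\end{gathered}
\end{equation}

Consider the map $\kappa=M\pr_L u:\mathcal T\to V$ and the subspace
\[W^+=\omega\otimes\bar e\otimes V(\tau_2)\otimes V(C)\otimes\Omega\ \subset\ V[\{\tau_0\}].\]
By our choices $\kappa$ vanishes on the orthogonal complement of $V(\tau_0)\otimes W^+$ in $\mathcal T$. It restricts to a fixed injection of $V(\tau_0)\otimes W^+$ into $\bar e\otimes\Pi_{D_3}\MM$. Likewise, $M$ embeds $L'$ into $\bar e\otimes\Pi_{\tau_3}\MM$.

Put $W=(W^+)^\circ$. Up to rescaling, this is a fixed Hermitian space. It has rank at least $4$ at all real places but $\infty_0$, and $\dim (L')^\circ=2\dim W$.

\begin{lemma}\label{compression}
Let $A$ be a braid supported in $\im M$. Put
\[U=(Aku)^{-1}k'(Aku),\qquad \Theta=\pr_{L'}(A-1)\kappa,\qquad \mu=c\bar cc'.\]
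Then $\langle(U-1)v,v'\rangle=\mu\langle\Theta v,\Theta v'\rangle$ for all $v,v'\in\mathcal T$.
\end{lemma}
\begin{proof}
We use (\ref{switch}) and (\ref{supps}) throughout. The vector $v$ is killed by $M$ and fixed by $k$. The vector $(u-1)v$ is killed by $M$ and by $\Pi_{D_1}$. Since $M\Pi_{D_1}=0$ and $\pr_Lv=0$, Proposition \ref{probe} gives
\[Mkuv=M(k-1)(u-1)v=c\,\kappa v.\]
Hence $Akuv=kuv+c(A-1)\kappa v$. The first term lies in $\mathcal T+\im\Pi_{D_3}$, which is orthogonal to $\supp k'$. The second lies in $\im M\subset\ker\Pi_{D_1}$, where the compression of $k'-1$ is $c'\pr_{L'}$.
\end{proof}

\subsection{Sums of conjugates}

We now show that $\Theta$ can be prescribed. The tree on $R$ has $q^{d-2}$ intervals of $q^2$ points. As $q$ is even, we can group them into pairs $(I,I')$ of adjacent intervals with the same parent. Let $\FF$ consist of $D_0,\tau_1,D_2,D_3,C$ and of $D_I,\tau_{I'}$ for all these pairs. By the choice of $\Omega$, the projector $\Pi_\FF$ does not vanish on $H$. Lemma \ref{short} gives a short braid $a$ outside $\FF$, supported in $\im\Pi_\FF$, which moves a vector of $H$. Thus
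\[J(a-1)J=1_{V(\tau_1)}\otimes Z,\qquad 0\neq Z\in\End\MM.\]
The operator $Z$ commutes with $\End V(C)$, and it vanishes on $\ker\Pi_C$ and on $\ker\Pi_{D_3}$. Its restriction to $\MM^\circ$ is therefore not scalar. Let $Z_0\neq0$ be the traceless part of this restriction.

Exchanging the intervals $I$ and $I'$ of a pair preserves the line $K\Omega$. Conjugate $a$ by all products of such exchanges. We obtain
\[\mathcal N=2^{\,q^{d-2}/2}\]
braids $a_1,\ldots,a_{\mathcal N}$, all with the same compression $1\otimes Z$. For any two of them there is an interval $I$ such that one is supported in $\im\Pi_{D_I}$ and the other in $\im\Pi_{\tau_I}$. Their supports are thus orthogonal. Notice that $\mathcal N$ is exponential in $n$.

Let $\Delta$ be the fixed group of braids outside $D_0,\tau_1,D_2,R$ and the first two points of $C$. Conjugating each $a_j$ by an element of $\Delta$ keeps the supports orthogonal and inside $\im M$. Let $\mathcal R$ be the $\OO$-span of the operators $\mathrm{Ad}\,x$, $x\in\Delta$, acting on $\End\MM^\circ\oplus\End\MM^\bullet$. It is a finitely generated $\OO$-module.

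Apply (D), with the curve around the first two points of $C$ as outer boundary. It shows that $\Delta$ is Zariski dense in $PGL(\MM^\circ)\times PGL(\MM^\bullet)$. So $K\mathcal R$ contains $\mathcal E=\End_K\mathfrak{sl}(\MM^\circ)$, extended by zero on the scalars and on $\End\MM^\bullet$. Fix a norm $\|\cdot\|$ on $\mathcal E\otimes_\Q\R$, and let $\|\cdot\|_0$ be the norm of the component at $\infty_0$.

The next lemma is a form of the exponential distortion exploited in \cite{LMR}.

\begin{lemma}\label{digits}
Every $\phi\in\mathcal R\cap\mathcal E$ is a sum of $O\bigl(\|\phi\|_0+\log(2+\|\phi\|)\bigr)$ terms $\zeta^j\mathrm{Ad}\,x$, with $x\in\Delta$.
\end{lemma}
\begin{proof}
Since $-1=\zeta+\cdots+\zeta^{p-1}$, any $\psi\in\mathcal R\cap\mathcal E$ is a sum of $O(\|\psi\|)$ such terms.

At a place other than $\infty_0$ the group $\Delta$ is irreducible on $\MM^\circ$ and preserves an indefinite form. It is thus unbounded, and by Burnside's theorem so are its traces. Hence some $\mathrm{Ad}\,x$ has an eigenvalue of modulus greater than $1$. The expanding subspaces of the elements of $\Delta$ span an invariant subspace of $\mathfrak{sl}(\MM^\circ)$, which must be the whole space.

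Consequently there are fixed $x_1,\ldots,x_b\in\Delta$ such that $\phi=\phi_0+\phi_1+\cdots+\phi_b$. Here $\phi_0$ is the component at $\infty_0$, each other $\phi_i$ lies in the expanding subspace of left multiplication by $X_i=\mathrm{Ad}\,x_i$, and $\|\phi_i\|=O(\|\phi\|)$.

Fix $i$. For $j\geq0$ choose $\psi_j\in\mathcal R\cap\mathcal E$ at bounded distance from $X_i^{-j}\phi_i$. We may take $\psi_l=0$ for some $l=O(\log(2+\|\phi\|))$. Then
\[\psi_0=\sum_{j<l}X_i^j(\psi_j-X_i\psi_{j+1}),\]
and the terms in parentheses are bounded. Subtracting these sums from $\phi$, for all $i$, leaves an element of $\mathcal R\cap\mathcal E$ of norm $O(1+\|\phi\|_0)$.
\end{proof}

\begin{lemma}\label{realize}
Let $\phi\in\mathcal R\cap\mathcal E$ satisfy $\|\phi\|_0+\log(2+\|\phi\|)\leq e^{o(n)}$. For large $d$ there is a braid $A$ supported in $\im M$ for which
\[\Theta=\pr_{L'}\bigl(1\otimes\phi(Z_0)\bigr)\kappa .\]
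In particular, $\Theta$ vanishes on the orthogonal complement of $V(\tau_0)\otimes W$ in $\mathcal T$.
\end{lemma}
\begin{proof}
Take $A=\prod_jx_ja_jx_j^{-1}$, with at most $\mathcal N$ factors and $x_j\in\Delta$. Orthogonality of the supports gives
\[J(A-1)J=1\otimes\sum_jx_jZx_j^{-1}.\]
We have $\kappa=J\Pi_{D_3}\kappa$ and $\pr_{L'}=\pr_{L'}\Pi_{\tau_3}J$. The twist around $\tau_3$ belongs to $\Delta$, and it acts on $\im\Pi_{D_3}$ and $\im\Pi_{\tau_3}$ by two distinct $p$-th roots of unity. Multiplying $x_j$ on the left by powers of this twist, we can thus multiply its contribution to $\Theta$ by any power of $\zeta$. By Lemma \ref{digits} only $e^{o(n)}\leq\mathcal N$ factors are needed.
\end{proof}

We also need to control the size of the coefficients. By \emph{height} we mean the logarithmic Weil height. If a nonzero element of $K$ has height at most $\eta$, then its denominator and its conjugates, and those of its inverse, are bounded by $e^{O(\eta)}$.

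\begin{lemma}\label{height}
The numbers $c,c'$ and the entries of $Z$ in a fixed basis have height $e^{o(n)}$.
\end{lemma}
\begin{proof}
Braids outside $R$ span $\End H$. So these numbers are fixed linear combinations of the traces $\tr(Jx(h-1))$, where $x$ is a fixed braid outside $R$ and $h$ is $k$, $k'$ or $a$. Up to conjugation by $f_R$, the projector $J$ is a product of $O(n)$ projectors $\Pi_I$, each a fixed polynomial in a Dehn twist. Finally, the trace of a braid of length $l$ is an algebraic integer whose conjugates are bounded by $e^{O(n+l)}$. Indeed, in the basis of walks each $\sigma_i^{\pm1}$ has at most two nonzero entries per column, taken from a fixed finite set.
\end{proof}

\subsection{Generators close to the identity}

Let $\Lambda$ be the stabilizer in $SU(W)$ of a fixed lattice. Each real factor is compact or of rank at least $4$, so $\Lambda$ has property (T). Fix a finite symmetric generating set, and write $\|\cdot\|_0$ for the operator norm at $\infty_0$.

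\begin{lemma}\label{generators}
There is a constant $C_0$ such that, for every integer $N\geq2$, the elements $h\in\Lambda$ of length at most $C_0\log N$ which satisfy
\[h\equiv1\pmod N,\qquad \|h-1\|_0\leq 1/N\]
generate a finite index subgroup of $\Lambda$.
\end{lemma}
\begin{proof}
Define the distance from $h$ to $h'$ to be $\min(1,\|h-h'\|_0)$ if they are congruent modulo $N$, and $1$ otherwise. This metric is bi-invariant, and the completion of $\Lambda$ is a compact group. It is covered by $N^{O(1)}$ balls of radius $1/4N$, so these balls have Haar measure at least $N^{-O(1)}$.

By property (T), the lazy random walk has a spectral gap on functions of mean zero, and this gap does not depend on $N$. Applying this to the indicator functions of two balls, we find $l=O(\log N)$ such that every element of $\Lambda$ lies within $1/2N$ of a word of length at most $l$.

Let $\Lambda'$ be generated by the words of length at most $2l+1$ within $1/N$ of the identity. Let $w$ have length at most $l$ and let $x$ be a generator. Choose $w'$ of length at most $l$ within $1/2N$ of $xw$. Then $xw\Lambda'=w'\Lambda'$. So the finitely many cosets $w\Lambda'$ are permuted by the generators, and they exhaust $\Lambda/\Lambda'$.
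\end{proof}

\subsection{Proof of Proposition \ref{sphere}}\label{end}

Let $\xi_1,\xi_2$ span the images of $P_1,P_2$ in $V(\tau_0)$. They form a basis of this plane. Choose fixed linear maps $j,j':W\to(L')^\circ$ with $\langle j'w,jw'\rangle=\langle w,w'\rangle$. Given $h\in\Lambda$ and $\nu\in F^\times$, we look for a braid $A$ such that
\begin{equation}\label{target}
\Theta(\xi_1\otimes w)=\nu\,jw,\qquad
\Theta(\xi_2\otimes w)=\frac{\langle\xi_2,\xi_1\rangle}{\mu\nu}\,j'(h-1)w\qquad(w\in W).
\end{equation}

The map $\kappa$ embeds $V(\tau_0)\otimes W$ into $\bar e\otimes\Pi_{D_3}\MM^\circ$, and $\pr_{L'}$ maps $\bar e\otimes\Pi_{\tau_3}\MM^\circ$ onto $(L')^\circ$. So every linear map $V(\tau_0)\otimes W\to(L')^\circ$ can be written as $\pr_{L'}(1\otimes Y)\kappa$, where $Y=\Pi_{\tau_3}Y\Pi_{D_3}\in\mathfrak{sl}(\MM^\circ)$ is a fixed linear function of that map. Choose a matrix coordinate $\epsilon$ with $\epsilon(Z_0)\neq0$. Then $Y=\phi(Z_0)$ for the element $\phi:X\mapsto\epsilon(X)\epsilon(Z_0)^{-1}Y$ of $\mathcal E$. For the map (\ref{target}) we obtain
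\[\phi=\nu\phi'+\nu^{-1}\phi''(h-1),\]
where $\phi'\in\mathcal E$ and the linear map $\phi'':\End W\to\mathcal E$ do not depend on $h$ or $\nu$. By Lemma \ref{height} their coefficients have height $e^{o(n)}$.

Take for $\nu$ a denominator of $\phi'$ times a sufficiently high power of a fixed nonzero integer of $F$ of modulus less than $1$ at $\infty_0$. In this way $\nu\phi'\in\mathcal R$ and $\|\nu\phi'\|_0\leq1$, while $\nu$ has height $e^{o(n)}$. Next choose an integer $N$, with $\log N\leq e^{o(n)}$, which is a multiple of the denominators of $\nu^{-1}\phi''$ and exceeds its norm at $\infty_0$.

If $h$ is one of the generators in Lemma \ref{generators}, then $\phi\in\mathcal R$, $\|\phi\|_0\leq2$ and $\log(2+\|\phi\|)\leq e^{o(n)}$, uniformly in $h$. For large $d$, Lemma \ref{realize} therefore solves (\ref{target}) for each of these generators, including $h=1$. We fix such a $d$, and we denote by $\Gamma$ the image of $B_n$ in $U(V)$.

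\begin{lemma}\label{amplify}
For each such $h$, some element of $\Gamma$ preserves $\im P_1$, acts on $\xi_1\otimes W$ by $h^{-1}$, and fixes the orthogonal complement of $\xi_1\otimes W$ in $\im P_1$.
\end{lemma}
\begin{proof}
Let $G$ act by $1\otimes h$ on $V(\tau_0)\otimes W$ and trivially on its orthogonal complement in $V$. It is unitary and commutes with $P_1,P_2$. Let $U$ be the braid of Lemma \ref{compression}. That lemma and (\ref{target}) give
\[P_1UP_2=GP_1P_2,\qquad\text{and hence}\qquad P_2U^{-1}P_1=P_2P_1G^{-1}.\]
So $Q=UP_2U^{-1}$ satisfies $P_1QP_1=\lambda P_1$. Put $b=-(1+t)$, so that $1+b+b^2\lambda=0$. Then
\[\sigma_1U\sigma_2U^{-1}P_1=(1+bP_1)(1+bQ)P_1=b\,QP_1=b\,UP_2P_1G^{-1}.\]
In the same way $\sigma_1\sigma_2P_1=bP_2P_1$. The braid $\gamma=(U\sigma_1\sigma_2)^{-1}\sigma_1U\sigma_2U^{-1}$ thus satisfies $\gamma P_1=P_1G^{-1}$.
\end{proof}

\noindent\emph{End of the proof of Proposition \ref{sphere}.}
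Let $\Gamma'$ be the group induced on $\im P_1\cong\V_{n-2}$ by the stabilizer of this subspace in $\Gamma$. It contains the image of $B_{n-2}$. By Lemmas \ref{generators} and \ref{amplify}, the subspace $\xi_1\otimes W$ is arithmetic for $\Gamma'$. By Proposition \ref{growth}, so is $\im P_1$.

It remains to control the action on $\ker P_1$. Let $U$ be the braid obtained for $h=1$. By Lemma \ref{compression}, it fixes a vector $v\in\mathcal T$ if and only if $\Theta v=0$. So it fixes $\im P_2$ pointwise, but not $\im P_1=P_1(\im P_2)$. Therefore it does not commute with $P_1$, and $\gamma=[\sigma_1,U]\neq1$.

The operator $(U-1)P_1$ has rank at most $\dim W$, so $\dim\supp\gamma\leq2\dim W$. Moreover, $U$ commutes with $P^\circ$ and fixes $\mathcal T^\bullet$ pointwise, so it commutes with $P_1$ on $V^\bullet$. Thus $\gamma$ is supported in $\im P^\circ$, and for large $d$ it is not scalar there.

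The projector $P^\circ$ is conjugate to $P_1$ under $\Gamma$. Hence the elements of $\Gamma$ supported in $\im P_1$ form a non-central normal subgroup of $\Gamma'$. By the normal subgroup theorem, $\im P_1$ is arithmetic for $\Gamma$. A last application of Proposition \ref{growth} shows that $V$ is arithmetic for $\Gamma$. Since the pure braid group has finite index in $B_n$, this proves Proposition \ref{sphere} and completes the proof of Theorem \ref{main}. \qed

{\small
\begin{thebibliography}{99}

\bibitem{Bar} D.~A. Barrington, Bounded-width polynomial-size branching programs recognize exactly those languages in $NC^1$, J. Comput. System Sci. 38 (1989), 150--164.

\bibitem{BCCKS} D. Berry, A. Childs, R. Cleve, R. Kothari and R. Somma, Exponential improvement in precision for simulating sparse Hamiltonians, Proc. STOC 2014, 283--292.

\bibitem{BHMV} C. Blanchet, N. Habegger, G. Masbaum and P. Vogel, Topological quantum field theories derived from the Kauffman bracket, Topology 34 (1995), 883--927.

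\bibitem{BW} A. Borel and N. Wallach, Continuous cohomology, discrete subgroups, and representations of reductive groups, 2nd ed., Amer. Math. Soc., 2000.

\bibitem{CW} A. Childs and N. Wiebe, Hamiltonian simulation using linear combinations of unitary operations, Quantum Inf. Comput. 12 (2012), 901--924.

\bibitem{DM} B. Deroin and J. March\'e, Toledo invariants of Topological Quantum Field Theories, arXiv:2207.09952.

\bibitem{DGS} R. Detcherry, P. Godfard and R. Santharoubane, On the density and surjectivity of $SO(3)$-Witten-Reshetikhin-Turaev quantum representations, arXiv:2607.09633.

\bibitem{DS} R. Detcherry and R. Santharoubane, On the kernel of $SO(3)$-Witten-Reshetikhin-Turaev quantum representations, arXiv:2309.11906.

\bibitem{FLW} M. Freedman, M. Larsen and Z. Wang, The two-eigenvalue problem and density of Jones representation of braid groups, Comm. Math. Phys. 228 (2002), 177--199.

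\bibitem{F1} L. Funar, On the TQFT representations of the mapping class groups, Pacific J. Math. 188 (1999), 251--274.

\bibitem{F2} L. Funar, Zariski density and finite quotients of mapping class groups, Int. Math. Res. Not. 2013, 2078--2096.

\bibitem{F3} L. Funar, On mapping class group quotients by powers of Dehn twists and their representations, arXiv:2009.05961.

\bibitem{FK} L. Funar and T. Kohno, On Burau representations at roots of unity, arXiv:0907.0568.

\bibitem{FP} L. Funar and W. Pitsch, Images of quantum representations of mapping class groups and Dupont-Guichardet-Wigner quasi-homomorphisms, J. Inst. Math. Jussieu 17 (2018), 277--304.

\bibitem{GM} P. Gilmer and G. Masbaum, Integral lattices in TQFT, Ann. Sci. \'Ecole Norm. Sup. 40 (2007), 815--844.

\bibitem{Go} P. Godfard, Rigidity of Fibonacci representations of mapping class groups, arXiv:2303.15366.

\bibitem{Kn} M. Kneser, Normalteiler ganzzahliger Spingruppen, J. Reine Angew. Math. 311/312 (1979), 191--214.

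\bibitem{KS} T. Koberda and R. Santharoubane, Irreducibility of quantum representations of mapping class groups with boundary, arXiv:1701.08901.

\bibitem{LMR} A. Lubotzky, S. Mozes and M.~S. Raghunathan, Cyclic subgroups of exponential growth and metrics on discrete groups, C. R. Acad. Sci. Paris 317 (1993), 735--740.

\bibitem{Mar} G.~A. Margulis, Discrete subgroups of semisimple Lie groups, Springer, 1991.

\bibitem{McM} C. McMullen, Braid groups and Hodge theory, Math. Ann. 355 (2013), 893--946.

\bibitem{MN} G. Menet and D.-M. Nguyen, Representations of braid groups via cyclic covers of the sphere: Zariski closure and arithmeticity, arXiv:2310.10401.

\bibitem{PlR} V. Platonov and A. Rapinchuk, Algebraic groups and number theory, Academic Press, 1994.

\bibitem{PrR} G. Prasad and A. Rapinchuk, Computation of the metaplectic kernel, Publ. Math. IH\'ES 84 (1996), 91--187.

\bibitem{Ven} T.~N. Venkataramana, Image of the Burau representation at $d$-th roots of unity, Ann. of Math. 179 (2014), 1041--1083.

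\bibitem{Wen} H. Wenzl, On sequences of projections, C. R. Math. Rep. Acad. Sci. Canada 9 (1987), 5--9.

\end{thebibliography}
}

\end{document}
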